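\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
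\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ml}{\mathrm{ml}}

\begin{document}

\title[Failure of Kodaira vanishing]{The failure of Kodaira vanishing on moduli of abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every positive characteristic there are Shimura varieties of good reduction on which Kodaira vanishing fails. For each odd prime $p$ it fails for powers of the Hodge bundle on the Siegel modular varieties of degree $p$, at every level prime to $p$. It also fails for powers of the bundle of half-forms, by an amount which is unbounded in the level. For each prime $p$ it fails for an ample line bundle on a compact unitary Shimura variety. As an application, we obtain Siegel cusp forms modulo $3$, of degree three and weights $6$ and $11/2$, which do not lift to characteristic zero.
\end{abstract}
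\maketitle

\section{Introduction}

A modular form of integral weight is a section of a power of the Hodge bundle $\omega$ over a moduli space of abelian schemes. Candelori \cite{Can} uses the transformation laws of algebraic theta functions to describe forms of half-integral weight in the same way, with $\omega$ replaced by a bundle of half-forms. These definitions make sense over general base rings, and the first question about them is whether they commute with base change. This is governed by higher coherent cohomology. Let $X$ be a smooth toroidal compactification of the Siegel modular variety of degree $g$ and level $N\geq 3$, with boundary $D$ and dimension $d=g(g+1)/2$. Over $\CC$ one has
\begin{equation}\label{eq:kodaira}
H^j(X,\omega^{w}(-D))=0\qquad\text{for } j>0,\ w>g+1 .
\end{equation}
In characteristic $p\nmid N$ and integral weight, \eqref{eq:kodaira} is due to Katz for $g=1$ \cite[Thm. 1.7.1]{Katz}. Stroh \cite{Stroh} treated $g=2,3$ under restrictions on $p$, and Lan and Suh \cite{LS} treated all Shimura varieties of PEL type for $p\geq d$. The last two works rest on the method of Deligne, Illusie and Raynaud \cite{DI}, which is where the bounds on $p$ come from. See \cite{GM} for a discussion of the lifting problem. Since $X$ lifts to the Witt vectors, unlike Raynaud's counterexamples to Kodaira vanishing \cite{Ray}, one may ask whether \eqref{eq:kodaira} holds at all primes of good reduction. We show that every odd prime is an exception for some $g$.

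Section \ref{sec:frob} contains the mechanism. To a symmetric differential of degree $p$ on a liftable variety we attach a cohomology class of degree $2p-2$, with coefficients in the cokernel of Frobenius. This class can be computed equivariantly on the $p$-th power of a curve, and it is non-zero there (Thm. \ref{thm:criterion}). The starting point is the map out of the derived symmetric power $S^p(\Omega^1[-1])$ that Petrov \cite{Pet} used to describe the first obstruction to decomposing the de Rham complex. Petrov's examples are built from classifying stacks, and their classes are detected in the cohomology of finite groups of Lie type. Here the class is made scalar by a symmetric differential, and a cyclic group suffices to detect it.

In Section \ref{sec:shimura} we apply this to the determinant $\det(d\tau)$ on the Siegel space of degree $g=p$, multiplied by theta constants. The outcome is our main result (Thm. \ref{thm:siegel}, Cor. \ref{cor:torsion}):
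\begin{quote}\itshape
Let $p$ be odd, let $g=p$, and let $\kappa\in\{\frac12,1,\frac32,2\}$ satisfy $p\kappa>2$. Let $N\geq3$ be prime to $p$, and divisible by $8$ if $\kappa\neq2$. Then \eqref{eq:kodaira} is false in characteristic $p$ for $w=g+1+\kappa$ or for $w=g+1+p\kappa$. If $\kappa\ne2$, the total dimension of the offending groups is unbounded as $N$ varies.
\end{quote}
The same argument applies to compact unitary Shimura varieties of signature $(p,p)$. There the line bundle is ample and $p=2$ is allowed (Thm. \ref{thm:unitary}).

In Section \ref{sec:three} we take $g=p=3$ and locate the failure exactly: it occurs in $H^1$. Hence there are cusp forms modulo $3$ of weight $6$, at every level $N\geq 4$ prime to $3$, which are not reductions of classical cusp forms. In weight $11/2$ the number of independent such forms is unbounded in the level (Thm. \ref{thm:lifting}).

For $p\geq5$ we do not determine which of the two weights is responsible, nor the cohomological degree, and so we do not obtain non-liftable cusp forms. We also leave open what happens when $p<d$ and $p\ne g$.

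\subsection{Notation}
We write $k=\overline{\FF}_p$, $W=W(k)$ and $W_2=W/p^2$. The absolute Frobenius is $F$, and $B_X=F_*\cO_X/\cO_X$ for a reduced $k$-scheme $X$. For a line bundle $\cL$ there is an exact sequence
\begin{equation}\label{eq:B}
0\to \cL^{-1}\to F_*\cL^{-p}\to B_X\otimes\cL^{-1}\to0 .
\end{equation}
We put $h^i=\dim_kH^i$. The cyclic group of order $p$ is $C$. It acts on $p$-fold products by permuting the factors, and $H^i_C$ denotes equivariant cohomology. Since $C$ has no non-trivial character over $k$, a line bundle on a connected proper variety has at most one $C$-linearization. Differential forms are always logarithmic along the boundary: $\Omega_X$ means $\Omega^1_X(\log D)$, and $\Omega^j_X=\Lambda^j\Omega_X$.

\section{Frobenius liftings and symmetric differentials}\label{sec:frob}

\subsection{}
Let $\cP$ be the category of strict polynomial functors of degree $p$ over $\FF_p$ \cite[\S2]{FS}. Write $I$ for the identity functor and $I^{(1)}$ for its Frobenius twist. By \cite[Thm. 2.10]{FS}, for a finite-dimensional vector space $K$ the functor $S^p(I\otimes K)$ is injective, and
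\begin{equation}\label{eq:yoneda}
\Hom_{\cP}(\Phi,S^p(I\otimes K))=\Phi(K^\vee)^\vee .
\end{equation}
In particular $I^{\otimes p}$ is injective, and $\Hom(S^p,I^{\otimes p})$ is spanned by the symmetrization map. The \emph{multilinear part} $\Phi^{\ml}$ of $\Phi$ is the weight space of weight $(1,\dots,1)$ in $\Phi(\FF_p^{\,p})$. It is a $C$-module, and $\Phi\mapsto\Phi^{\ml}$ is exact.

Let $K^q=\{z\in\FF_p^{q+1}:\sum z_i=0\}$. These spaces form a cosimplicial vector space $K^\bullet$ whose cohomology is $\FF_p$, in degree one. Put
\[
M^\bullet=S^p(I\otimes K^\bullet),\qquad P^\bullet=I^{(1)}\otimes K^\bullet\subseteq M^\bullet,\qquad Q^\bullet=M^\bullet/P^\bullet ,
\]
where $P^\bullet$ is spanned by the $p$-th powers. We regard these as cochain complexes in $\cP$, so that $P^\bullet\simeq I^{(1)}[-1]$. The complex $M^\bullet(V)$ is the part of polynomial degree $p$ in the standard complex of the vector group $V^\vee$, whose cohomology is given in \cite[I.4.27]{Jan}. Its $H^1$ is accounted for by $P^\bullet$. If $p=2$, what remains is $Q^\bullet\simeq S^2[-2]$. If $p$ is odd, there remains an exact triangle
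\begin{equation}\label{eq:triangle}
I^{(1)}[-2]\to Q^\bullet\to\Lambda^p[-p]\to I^{(1)}[-1].
\end{equation}
In both cases $(Q^\bullet)^{\ml}=(K^\bullet)^{\otimes p}\simeq\FF_p[-p]$, because $(I^{(1)})^{\ml}=0$.

\begin{proposition}\label{prop:sigma}
There is a morphism $\sigma:S^p\to Q^\bullet[2p-2]$ in $D^+(\cP)$ whose multilinear part is a non-zero class $\xi\in H^{p-2}(C,\FF_p)$.
\end{proposition}

\begin{proof}
For $p=2$ take the identity of $S^2$. Let $p$ be odd, and consider the Koszul complex
\[
0\to\Lambda^p\to\Lambda^{p-1}\otimes S^1\to\dots\to\Lambda^2\otimes S^{p-2}\to\Lambda^1\otimes S^{p-1}\to S^p\to0 .
\]
For $1\leq a\leq p-1$ the functor $\Lambda^a\otimes S^{p-a}$ is a direct summand of $I^{\otimes p}$, so this is an injective resolution of $\Lambda^p$. For $a\geq2$ the symmetrization map has no component in this summand, so $\Hom(S^p,\Lambda^a\otimes S^{p-a})=0$. It follows that
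\begin{equation}\label{eq:low}
\Ext^i(S^p,\Lambda^p)=0\qquad\text{for } i<p-2 .
\end{equation}
Let $J$ be the kernel of $\Lambda^1\otimes S^{p-1}\to S^p$. By Euler's identity, the de Rham differential of $S^p$ takes values in $J$. Its image under the connecting maps is a class $s\in\Ext^{p-2}(S^p,\Lambda^p)$.

We claim that $s^{\ml}\neq0$. For $1\leq a\leq p-1$ the module $(\Lambda^a\otimes S^{p-a})^{\ml}$ has a basis indexed by the $a$-element subsets of $\{1,\dots,p\}$, so it is free over $\FF_p[C]$. The module $J^{\ml}$ is the augmentation ideal of $\FF_p[C]$, and the de Rham differential picks out the norm element. The norm annihilates $J^{\ml}$, so this element is non-zero in the Tate group $\hat H^0(C,J^{\ml})$. The connecting maps are isomorphisms in Tate cohomology, which proves the claim.

It remains to lift $s$ through \eqref{eq:triangle}. Put $a_n=\dim\Ext^n(S^p,I^{(1)})$. The obstruction lies in $\Ext^{2p-3}(S^p,I^{(1)})$, so we need $a_{2p-3}=0$. By \eqref{eq:yoneda}, $R\Hom(S^p,M^\bullet)$ is the divided power $\Gamma^p(K^\bullet)$. This is dual to the weight $p$ part of the bar complex of the ring $\FF_p[t]$, so it is acyclic. Hence $\Hom(S^p,Q^\bullet[n])\cong\Hom(S^p,P^\bullet[n+1])$ has dimension $a_n$, and \eqref{eq:triangle} gives
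\[
a_n\leq a_{n-2}+\dim\Ext^{n-p}(S^p,\Lambda^p).
\]
By \eqref{eq:low} and induction, $a_n=0$ for $n<2p-2$. So $s$ lifts to a morphism $\sigma$, and $\sigma^{\ml}=s^{\ml}\neq 0$.
\end{proof}

\subsection{}
By a \emph{lifted variety} we mean a log smooth scheme over $W_2$, the base having trivial log structure, together with its special fiber $X$. We only need smooth schemes with a relative normal crossings divisor, possibly empty, and their toroidal modifications. Morphisms and group actions are understood to be given over $W_2$.

The local liftings of the logarithmic Frobenius of $X$ form a torsor under $(F^*\Omega_X)^\vee$ \cite[3.9, 4.12]{Kato}. Let $T_X\to X$ be its total space, an affine bundle. For a morphism $f:Y\to X$, the torsor $f^*T_X$ is obtained from $T_Y$ by pushing out along $df$. Indeed, both are identified with the torsor of liftings of $f\circ F=F\circ f$. In particular $T_{X\times Y}=T_X\times T_Y$.

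Let $\cA^q$ be the direct image on $X$ of the structure sheaf of the $(q+1)$-fold fiber power of $T_X$. Since $T_X$ has local sections, $\cA^\bullet$ is a resolution of $\cO_X$. The cokernel $\cB^\bullet$ of Frobenius $\cA^\bullet\to F_*\cA^\bullet$ is therefore a resolution of $B_X$. For $v\in\Omega_X$ and $z\in K^q$, the expression $\langle\sum z_it_i,F^*v\rangle$ is a well-defined function of $(t_0,\dots,t_q)$, because $\sum z_i=0$. This gives an $\cO_X$-linear cosimplicial map
\begin{equation}\label{eq:linear}
\Omega_X\otimes K^\bullet\longrightarrow F_*\cA^\bullet ,
\end{equation}
which represents the class $e_X\in\Ext^1(\Omega_X,F_*\cO_X)$ of the torsor. Multiplying functions, we obtain $M^\bullet(\Omega_X)\to F_*\cA^\bullet$. This map sends $P^\bullet(\Omega_X)$ into the image of Frobenius, so it induces
\[
c_X:Q^\bullet(\Omega_X)\longrightarrow\cB^\bullet\simeq B_X .
\]
Evaluation on a vector bundle is an exact functor on $\cP$, so $\sigma$ can also be evaluated on $\Omega_X$.

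\begin{definition}
Suppose that $C$ acts on $X$. Let $\cL$ be a $C$-linearized line bundle on $X$, and let $\nu:\cL\to S^p\Omega_X$ be an equivariant map. We put
\[
\gamma(\nu)=c_X\circ\sigma\circ\nu\ \in\ H^{2p-2}_C(X,B_X\otimes\cL^{-1}).
\]
\end{definition}

Every step is functorial. So for an equivariant morphism $f:Y\to X$ we have $f^*\gamma(\nu)=\gamma(f^*\nu)$, where $f^*\nu:f^*\cL\to S^p\Omega_Y$ is the pull-back as a symmetric differential.

\subsection{}
Let $Z$ be a lifted smooth projective connected curve, possibly with boundary. Let $\cM$ be a line bundle on $Z$ with
\begin{equation}\label{eq:degree}
p\deg\cM>\deg\Omega_Z .
\end{equation}
A map $u:\cM\to\Omega_Z$ gives a symmetric differential $u^{\boxtimes p}=\prod_i\pr_i^*u:\cM^{\boxtimes p}\to S^p\Omega_{Z^p}$.

\begin{lemma}\label{lem:test}
If $u_1,\dots,u_r\in\Hom(\cM,\Omega_Z)$ are linearly independent, then so are the classes $\gamma(u_a^{\boxtimes p})$ on $Z^p$.
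\end{lemma}

\begin{proof}
Put $U=H^1(Z,B_Z\otimes\cM^{-1})$, and let $\epsilon(u)\in U$ be the image of $e_Z\circ u$. A local lifting $\tilde F$ of Frobenius splits the Cartier sequence
\[
0\to B_Z\to F_*\Omega_Z\to\Omega_Z\to0
\]
by $d\tilde F/p$. Two such splittings differ by the differential of the difference of the liftings \cite[proof of Thm. 2.1]{DI}. So, up to sign, $u\mapsto\epsilon(u)$ is the connecting map of this sequence for $\Hom(\cM,-)$. It is injective, since $\Hom(\cM,F_*\Omega_Z)=H^0(Z,\Omega_Z\otimes\cM^{-p})=0$ by \eqref{eq:degree}. Choose linear forms $\ell_b$ on $U$ with $\ell_b(\epsilon(u_a))=\delta_{ab}$.

Let $Y=Z^p$ and $\cL=\cM^{\boxtimes p}$. We have $\Omega_Y=\bigoplus_i\pr_i^*\Omega_Z$. For $\Phi\in\cP$, the sheaf $\Phi(\Omega_Y)$ therefore contains $\Phi^{\ml}\otimes\Omega_Z^{\boxtimes p}$ as a $C$-stable direct summand, functorially in $\Phi$. The map $u^{\boxtimes p}$ lands in this summand of $S^p\Omega_Y$. Hence
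\[
\gamma(u^{\boxtimes p})=\xi\cup y(u),
\]
where $y(u)\in H^p_C(Y,B_Y\otimes\cL^{-1})$ is the class of the map
\[
\cL[-p]\simeq (K^\bullet)^{\otimes p}\otimes\cL\longrightarrow\cB^\bullet
\]
induced by the product of $p$ copies of \eqref{eq:linear}. Forgetting the group action, $y(u)$ is, up to sign, the image of the external cup product of $p$ copies of $e_Z\circ u$.

There is an equivariant surjection $B_Y\to B_Z^{\boxtimes p}$. Following it by the projection to the top cohomology group, and then by $\ell_b^{\otimes p}$, gives $C$-equivariant maps
\[
R\Gamma(Y,B_Y\otimes\cL^{-1})\longrightarrow U^{\otimes p}[-p]\longrightarrow k[-p].
\]
No sign intervenes in the action, as $(-1)^{p-1}=1$ in $k$. The image of $y(u_a)$ lies in $H^0(C,k)=k$ and can be computed non-equivariantly. It equals $\pm\delta_{ab}$. So the image of $\gamma(u_a^{\boxtimes p})$ in $H^{p-2}(C,k)$ is $\pm\delta_{ab}\,\xi$, and $\xi\ne0$.
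\end{proof}

\begin{theorem}\label{thm:criterion}
Let $X$ be a proper lifted variety with an action of $C$, and let $\cL$ be a $C$-linearized line bundle on $X$. Let $Z$, $\cM$ and $u_1,\dots,u_r$ be as in Lemma \ref{lem:test}. Let $\pi:Y'\to Z^p$ be an equivariant proper toroidal modification, and let $\iota:Y'\to X$ be an equivariant morphism with $\iota^*\cL\cong\pi^*\cM^{\boxtimes p}$. Suppose that there are equivariant maps $\nu_a:\cL\to S^p\Omega_X$ with $\iota^*\nu_a=\pi^*u_a^{\boxtimes p}$ for $1\le a\le r$. Then
\[
\sum_{i\leq2p-1}h^i(X,\cL^{-1})+\sum_{i\leq2p-2}h^i(X,\cL^{-p})\ \geq\ r .
\]
\end{theorem}

\begin{proof}
We have $R\pi_*\cO_{Y'}=\cO_{Z^p}$ \cite[I.3]{KKMS}. By \eqref{eq:B}, $\pi^*$ is then an isomorphism on the equivariant cohomology of $B\otimes(\cM^{\boxtimes p})^{-1}$. Lemma \ref{lem:test} and functoriality show that the classes $\gamma(\nu_a)$ are linearly independent. For a finite-dimensional $k[C]$-module $H$ one has $\dim H^j(C,H)\leq\dim H$ for all $j$. The Hochschild--Serre spectral sequence thus gives
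\[
r\leq\dim H_C^{2p-2}(X,B_X\otimes\cL^{-1})\leq\sum_{i\leq2p-2}h^i(X,B_X\otimes\cL^{-1}),
\]
and we conclude by \eqref{eq:B}.
\end{proof}

\section{Hodge bundles and half-forms}\label{sec:shimura}

\subsection{}\label{sub:siegel}
Let $p$ be odd and let $N\geq3$ be prime to $p$. Fix a primitive $N$-th root of unity in $W$. Let $X_W$ be a smooth projective toroidal compactification of the moduli scheme of principally polarized abelian schemes of dimension $g$ with symplectic level $N$ structure, and let $X$ be its special fiber. We use the following facts from \cite[IV.6.7, V.2.5, V.5.8]{FC}.

The boundary $D$ is a relative normal crossings divisor, and $\mathrm{Sp}_{2g}(\ZZ/N\ZZ)$ acts on $X_W$. The universal abelian scheme extends to a semi-abelian scheme. If $\cE$ is its bundle of invariant differentials and $\omega=\det\cE$, then the Kodaira--Spencer map is an isomorphism $S^2\cE\cong\Omega_X$. So the canonical bundle of $X$ is $\omega^{g+1}(-D)$. The bundle $\omega$ descends to an ample line bundle on the minimal compactification $X^*_W$.

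Suppose now that $8\mid N$, and consider the theta constants $\vartheta[b]$ with characteristics $b\in\{0,\frac12\}^{2g}$. Their products in pairs are modular forms of weight one and level $8$ \cite[II.5]{Tata}. By the $q$-expansion principle these products are sections of $\omega$ over $W$. The $\vartheta[b]$ have no common zero on $X_W^*$. In the interior, this is because the fourth power of a principal polarization is free of base points. At the boundary one reduces to lower degree by Siegel's operator (cf. \cite[V.2]{FC}). They therefore define a morphism from $X_W^*$ to a projective space.

\begin{definition}
The \emph{bundle of half-forms} $\omega^{1/2}$ is the pull-back of $\cO(1)$ under this morphism. Its square is $\omega$.
\end{definition}

In the interior this is the pull-back of the bundle of the same name in \cite{Can}. Exponents of $\omega$ will range over $\frac12\ZZ$ when $8\mid N$, and over $\ZZ$ otherwise. If $8m^2\mid N$ and $a\in\frac1m\ZZ$, the same references show that
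\[
\vartheta_a(\tau)=\sum_{n\in\ZZ^g+(a,\dots,a)}e^{\pi i\,n^t\tau n}
\]
is a section of $\omega^{1/2}$ over $W$.

\subsection{}
Take $g=p$. The group $C$ acts on $X_W$ through the cyclic permutation matrices. It permutes the $\vartheta[b]$, so it acts on $\omega^{1/2}$, and it fixes each $\vartheta_a$.

\begin{theorem}\label{thm:siegel}
Let $p$ be odd, let $g=p$, and let $\kappa\in\{\frac12,1,\frac32,2\}$ satisfy $p\kappa>2$. If $\kappa\neq2$, assume that $8\mid N$. Then
\[
\delta:=\sum_{i\leq2p-1}h^i(X,\omega^{-\kappa})+\sum_{i\leq2p-2}h^i(X,\omega^{-p\kappa})\ \geq\ 1 .
\]
If $\kappa\ne2$ and $8m^2\mid N$, then $\delta\geq m/2$.
\end{theorem}

\begin{proof}
Let $Z$ be the compactified modular curve of full level $N$, with the cusps as boundary, so that $\Omega_Z=\omega_Z^2$. Taking products of elliptic curves gives an equivariant morphism from the interior of $Z^p$ to $X$, defined over $W$. At the cusps, the monodromy forms of this family lie in the cone spanned by $x_1^2,\dots,x_p^2$. The cone decomposition defining $X$ is $\GL_p(\ZZ)$-invariant, so it induces a finite $C$-invariant subdivision of this cone. Let $\pi:Y'\to Z^p$ be the corresponding toroidal modification. By \cite[IV.5.7(5)]{FC} our morphism extends to $\iota:Y'\to X$.

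We omit $\pi^*$ from the notation. Then $\iota^*\cE=\bigoplus\pr_i^*\omega_Z$. By the functoriality of the Kodaira--Spencer map, $\iota^*\Omega_X\to\Omega_{Y'}$ is the projection of $S^2(\iota^*\cE)$ onto $\bigoplus\pr_i^*\omega_Z^2$. When $8\mid N$, the theta constants restrict to products of theta constants of degree one. Hence $\iota^*\omega^{1/2}=(\omega_Z^{1/2})^{\boxtimes p}$ and $\iota^*\vartheta_a=\vartheta_a^{\boxtimes p}$.

For a local basis $e_1,\dots,e_p$ of $\cE$, the products $e_ie_j$ form a symmetric matrix with entries in $\Omega_X$. Its determinant defines a canonical map
\[
\nu:\omega^2\longrightarrow S^p\Omega_X,\qquad (e_1\wedge\dots\wedge e_p)^2\longmapsto\det(e_ie_j).
\]
On $Y'$ the matrix becomes diagonal. So $\iota^*\nu=u^{\boxtimes p}$, where $u:\omega_Z^2\to\Omega_Z$ is the Kodaira--Spencer isomorphism.

We apply Thm. \ref{thm:criterion} with $\cL=\omega^\kappa$ and $\cM=\omega_Z^\kappa$. Condition \eqref{eq:degree} reads $p\kappa>2$. For $\kappa=2$ we use $\nu$ itself. For $\kappa<2$ and $8m^2\mid N$ we use
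\[
\nu_a=\vartheta_a\,\vartheta_0^{\,3-2\kappa}\,\nu,\qquad u_a=\vartheta_a\,\vartheta_0^{\,3-2\kappa}\,u,\qquad a\in\tfrac1m\ZZ,\quad 0\leq a<\tfrac12 .
\]
On $Z$ the series $\vartheta_a$ begins with $q^{a^2/2}$, with coefficient one. So the $u_a$ are linearly independent modulo $p$, and there are at least $m/2$ of them.
\end{proof}

Note that $d-(2p-1)=(p-1)(p-2)/2$ is positive. Thus all the groups counted by $\delta$ lie below the top degree.

\subsection{}
In Thm. \ref{thm:siegel} the bundle $\omega$ is only nef and big on $X$. On compact Shimura varieties we obtain ample examples, and we can include $p=2$.

Let $p$ be any prime. Choose a quartic CM field $L$ in which $p$ splits completely. Choose a Hermitian plane $H$ over $L$ with signature $(1,1)$ at one archimedean place and $(2,0)$ at the other, and a lattice in $H$ which is self-dual at $p$. Consider the PEL moduli schemes over $W$ attached to $H$ and to $H^{\oplus p}$, with sufficiently divisible principal level prime to $p$. They are smooth, of relative dimensions $1$ and $p^2$. They are projective because of the definite place, and their Hodge bundles are ample \cite[\S\S1.4.1, 5.3.3, 7.2]{Lan}.

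Let $Z_W$ be a connected component of the first scheme. Taking products of abelian schemes maps $Z_W^p$ equivariantly to a connected component $X_W$ of the second. Let $\cE',\cE''$ be the two eigenbundles of $\cE$ belonging to the indefinite place. They have rank $p$ on $X_W$, and $\Omega_X\cong\cE'\otimes\cE''$ \cite[\S2.3.5]{Lan}. Put $\cL=\det\cE'\otimes\det\cE''$, so that $\cL^p$ is the canonical bundle.

\begin{theorem}\label{thm:unitary}
The line bundle $\cL$ is ample on the smooth projective variety $X$, which has dimension $p^2$. There is an $i\leq2p-1<p^2$ such that $H^i(X,\cL^{-1})\neq0$ or $H^i(X,\cL^{-p})\neq0$.
\end{theorem}

\begin{proof}
The remaining non-zero eigenbundle of $\cE$ is an eigenbundle of the relative de Rham cohomology. It carries a connection on the generic fiber, so its determinant is numerically trivial on both fibers. Hence $\cL$ is numerically equivalent to $\det\cE$, and is ample. For the same reason $\deg\Omega_Z>0$, so $\cM=\Omega_Z$ satisfies \eqref{eq:degree}. Let $e'_i$ and $e''_j$ be local bases of $\cE'$ and $\cE''$. The determinant of the matrix $(e_i'\otimes e_j'')$ defines $\nu:\cL\to S^p\Omega_X$. As before, $\nu$ restricts to $\mathrm{id}^{\boxtimes p}$ on $Z^p$. Now apply Thm. \ref{thm:criterion} with $Y'=Z^p$.
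\end{proof}

\subsection{Analytic Theory}\label{sub:analytic}
We return to the Siegel case. Over $\CC$, the form $\nu$ is a constant multiple of $\det(d\tau_{ij})$, and $\iota$ is induced by the inclusion of the diagonal matrices in the Siegel space. The sections of $\omega^w(-D)$ are the classical cusp forms of weight $w$ on $\Gamma(N)$, with the theta multiplier when $w\notin\ZZ$. For $w>g+1$, the bundle $\omega^w(-D)$ is the canonical bundle twisted by a nef and big line bundle. So \eqref{eq:kodaira} holds over $\CC$ by the Kawamata--Viehweg theorem, and the classes found above come from torsion.

\begin{corollary}\label{cor:torsion}
In the situation of Thm. \ref{thm:siegel}, there are a weight $w\in\{g+1+\kappa,\ g+1+p\kappa\}$ and a degree $j\geq(p-1)(p-2)/2$ with $H^j(X,\omega^w(-D))\neq0$. For this $w$, one of the $W$-modules $H^j(X_W,\omega^w(-D))$ and $H^{j+1}(X_W,\omega^w(-D))$ is non-zero and of finite length.
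\end{corollary}

\begin{proof}
The first claim is Serre duality. The second follows from the long exact sequence of multiplication by $p$ and the vanishing in characteristic zero.
\end{proof}

\section{Cusp forms of degree three}\label{sec:three}

\subsection{}
In this section $g=p=3$, so $d=6$. Our aim is to show that all but one of the groups in Thm. \ref{thm:siegel} vanish. For a representation $R$ of $\GL_3$ over $k$, write $R(\cE)$ for the associated bundle on $X$. The higher direct images of $R(\cE)(-D)$ on $X^*$ are zero \cite[Thm. 3.9]{Koecher}. Serre vanishing on $X^*$ and Serre duality on $X$ then give
\begin{equation}\label{eq:serre}
H^i(X,R(\cE)\otimes\omega^{-t})=0\qquad\text{for } i<6 \text{ and } t\gg0 .
\end{equation}

Let $x\in X(k)$ be an interior point, with abelian threefold $A_x$. A \emph{splitting} of $x$ is an isogeny $E\times A'\to A_x$ of degree prime to $3$, with $E$ an elliptic curve, under which the polarization pulls back to a product polarization. Let $E$ vary over a complete modular curve $Z'$ of sufficiently divisible level prime to $3$. Let $A'$ vary in any polarized deformation over $S=\Spec k$ or $S=\Spec k[[s]]$. The kernel of the isogeny and the level structure are \'etale, so they deform as well. We obtain a morphism
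\begin{equation}\label{eq:family}
Z'\times S\longrightarrow X
\end{equation}
passing through $x$. It is defined at the cusps because the toric rank there is one. The pull-back of $\cE$ is $\omega_{Z'}\oplus\cE_{A'}$.

\begin{lemma}\label{lem:H0}
\begin{itemize}
\item[(a)] If $R$ is homogeneous of degree less than $3t$, then $H^0(X,R(\cE)\otimes\omega^{-t})=0$.
\item[(b)] If $t>1$, then $H^0(X,\Omega^3_X\otimes\omega^{-t})=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f$ be a section of $R(\cE)\otimes\omega^{-t}$. Fix an ordinary elliptic curve $E$. The prime-to-$3$ Hecke orbit of $E^3$ is Zariski dense \cite{Chai}, so it suffices to show that $f(x)=0$ for $x$ in this orbit.

Choose a basis of $\ZZ_{(3)}^3$ which is orthogonal for the standard form. It gives a basis of $\cE_x$, and each of its three vectors gives a splitting of $x$. Restrict $f$ to the curve \eqref{eq:family} of the $i$-th splitting, with $S=\Spec k$. There the weight space of weight $\mu=(\mu_1,\mu_2,\mu_3)$ contributes line bundles of degree $(\mu_i-t)\deg\omega_{Z'}$. So $f(x)$ involves only weights with $\mu_1,\mu_2,\mu_3\geq t$. This proves (a).

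In (b) we have $R=\Lambda^3S^2$, of degree $6$, and the only possible weight is $(2,2,2)$. For the standard basis, this weight space is spanned by
\[
e_1^2\wedge e_2^2\wedge e_3^2\qquad\text{and}\qquad e_1e_2\wedge e_2e_3\wedge e_3e_1 .
\]
The transposition of $e_1$ and $e_2$ acts on it by $-1$. In the orthogonal basis $e_1+e_2,\ e_1-e_2,\ e_3$, the same transposition is $\mathrm{diag}(1,-1,1)$. So it acts by $+1$ on the weight space $(2,2,2)$ for that basis. As $f(x)$ lies in both spaces, it is zero.
\end{proof}

\subsection{}
Put $\cF=\Lambda^3S^2(\cE^\vee)$, so that $\Omega_X^3\cong\cF\otimes\omega^4$. The Verschiebung of the semi-abelian scheme gives a map $F^*\cE^\vee\to\cE^\vee$, which is invertible exactly on the ordinary locus. It induces an injection $\phi:F^*\cF\to\cF$, whose cokernel $\cQ$ is supported on the non-ordinary divisor $\Delta$. This divisor contains no component of $D$, and it is irreducible by \cite[Thm. A]{CO}.

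\begin{lemma}\label{lem:Q}
$H^0(X,\cQ\otimes\omega^{-c})=0$ for all $c>0$.
\end{lemma}

\begin{proof}
Let $\Xi\subseteq\Delta$ be the set of interior points admitting a splitting with $E$ ordinary and $A'$ non-ordinary. We first check that $\Xi$ is dense in $\Delta$. Let $A'$ be a non-ordinary principally polarized surface, and let $P\in A'$ be a torsion point of order prime to $3$. The extension of $A'$ by $\mathbb{G}_m$ classified by $P$ defines points of $D$. These are limits of families isogenous, in degree prime to $3$, to the product of $A'$ with a Tate curve. To see this, move the product family by the unipotent Hecke operator which acts on this boundary component as translation by $P$. As $A'$ and $P$ vary, these points are dense in a subvariety of $D$ of dimension $2+2=4$. No component of the closure of $\Xi$ lies in $D$, so this closure has dimension at least $5$. Hence it equals $\Delta$.

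Suppose that $v$ is a non-zero section of $\cQ\otimes\omega^{-c}$. The sheaf $\cQ$ is the cokernel of an injection of vector bundles of equal rank, so its only associated point is the generic point of $\Delta$. Near that point we may write $\cQ\cong\bigoplus\cO/h^{n_i}$, where $h$ is an equation of $\Delta$, and some coordinate of $v$ is a unit times $h^n$ with $n<n_i$. Pick $x\in\Xi$ in this neighborhood. Choose a deformation of $A'$ over $S=\Spec k[[s]]$ with ordinary generic fiber, and form \eqref{eq:family}. The function $h$ pulls back to a non-zero element of the maximal ideal at the given point above $x$. So the pull-back of $v$ has a non-zero germ at that point.

On $Z'\times S$ we have decompositions
\[
\cF=\bigoplus_{j\geq0}\omega_{Z'}^{-j}\otimes\cF_j,\qquad \phi=\bigoplus_{j\ge0} h_{Z'}^{\,j}\otimes\phi_j .
\]
Here $h_{Z'}$ is the Hasse invariant of $Z'$, and $\cF_j,\phi_j$ come from $S$. Thus the pull-back of $\cQ$ maps onto $\bigoplus_j\omega_{Z'}^{-j}\otimes\coker\phi_j$. This map is an isomorphism near our point, since $E$ is ordinary. Each $\coker\phi_j$ has finite length. After twisting by $\omega^{-c}$, the target is therefore a successive extension of line bundles of negative degree on $Z'$, and has no non-zero section. This is a contradiction.
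\end{proof}

\begin{lemma}\label{lem:H1}
$H^1(X,\Omega^3_X\otimes\omega^{-t})=0$ for $t>4$.
\end{lemma}

\begin{proof}
Let $c=t-4>0$ and $\cG=\cF\otimes\omega^{-c}$. Consider the maps
\[
H^1(X,\cG)\xrightarrow{\ F^*\ }H^1(X,F^*\cF\otimes\omega^{-3c})\xrightarrow{\ \phi\ }H^1(X,\cF\otimes\omega^{-3c}).
\]
The kernel of the first is a quotient of $H^0(X,\cG\otimes B_X)$. This group embeds in $H^0(X,F^*\cG\otimes\Omega_X)$, which is zero by Lemma \ref{lem:H0}(a). The second map is injective by Lemma \ref{lem:Q}. Iterating, we embed $H^1(X,\cG)$ in a group which vanishes by \eqref{eq:serre}.
\end{proof}

\subsection{}
We can now extend the argument of Deligne, Illusie and Raynaud up to degree four.

\begin{proposition}\label{prop:vanishing}
If $t>4/3$, then $H^i(X,\omega^{-t})=0$ for $i\leq4$.
\end{proposition}

\begin{proof}
Let $\mathrm{V}(t)$ be the statement that $H^i(X,\Omega_X^j\otimes\omega^{-t})=0$ whenever $i+j\leq4$. It holds for $t\gg0$ by \eqref{eq:serre}.

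Suppose that $t>1$ and that $\mathrm{V}(3t)$ holds. The terms of the complex $F_*\Omega_X^\bullet\otimes\omega^{-t}$ are $F_*(\Omega^j_X\otimes\omega^{-3t})$, so its hypercohomology vanishes in degrees $\leq4$. The cohomology sheaves of $F_*\Omega_X^\bullet$ are the $\Omega_X^j$, by the Cartier isomorphism. The truncation $\tau_{\geq3}F_*\Omega_X^\bullet\otimes\omega^{-t}$ thus has no hypercohomology in degrees $\leq2$. In degree $3$ its hypercohomology is $H^0(X,\Omega_X^3\otimes\omega^{-t})$, which is zero by Lemma \ref{lem:H0}(b). Hence $\tau_{\leq2}F_*\Omega_X^\bullet\otimes\omega^{-t}$ has no hypercohomology in degrees $\leq4$. Since $(X,D)$ lifts to $W_2$, we have $\tau_{\leq2}F_*\Omega_X^\bullet\simeq\bigoplus_{j\leq2}\Omega_X^j[-j]$ \cite[4.2]{DI}. Therefore
\begin{equation}\label{eq:step}
H^i(X,\Omega_X^j\otimes\omega^{-t})=0\qquad\text{for } j\leq2,\ i+j\leq4 .
\end{equation}
If $t>4$, the remaining cases $(i,j)=(0,3),(0,4),(1,3)$ of $\mathrm{V}(t)$ follow from Lemmas \ref{lem:H0} and \ref{lem:H1}. By descending induction, $\mathrm{V}(t)$ holds for all $t>4$. Then \eqref{eq:step} holds for all $t>4/3$.
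\end{proof}

\subsection{Analytic Theory}
Let $S_w(N,k)=H^0(X,\omega^w(-D))$ be the space of geometric cusp forms of degree three over $k=\overline{\FF}_3$. Let $S_w(N,\CC)$ be the classical space of Sec. \ref{sub:analytic}. The reductions of cusp forms from characteristic zero span a subspace of $S_w(N,k)$ of dimension $\dim S_w(N,\CC)$.

\begin{theorem}\label{thm:lifting}
Let $N\geq4$ be prime to $3$.
\begin{itemize}
\item[(a)] $\dim S_6(N,k)>\dim S_6(N,\CC)$.
\item[(b)] If $8m^2\mid N$, then $\dim S_{11/2}(N,k)\geq\dim S_{11/2}(N,\CC)+m/2$.
\end{itemize}
In particular, in both weights there are cusp forms modulo $3$ which do not lift to characteristic zero.
\end{theorem}

\begin{proof}
Let $\kappa=2$ in case (a) and $\kappa=3/2$ in case (b), and put $w=4+\kappa$. By Prop. \ref{prop:vanishing}, the number $\delta$ of Thm. \ref{thm:siegel} equals $h^5(X,\omega^{-\kappa})$. By Serre duality,
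\[
h^1(X,\omega^w(-D))=\delta,\qquad h^j(X,\omega^w(-D))=0\quad\text{for } j\geq2 .
\]
The Euler characteristic is the same on both fibers of $X_W$, and in characteristic zero it is $\dim S_w(N,\CC)$. Hence $\dim S_w(N,k)=\dim S_w(N,\CC)+\delta$, and Thm. \ref{thm:siegel} gives the stated bounds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Can} L. Candelori, \emph{The transformation laws of algebraic theta functions}, arXiv preprint, September 2016.

\bibitem{Chai} C.-L. Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. 121 (1995).

\bibitem{CO} C.-L. Chai and F. Oort, \emph{Monodromy and irreducibility of leaves}, Ann. of Math. 173 (2011).

\bibitem{DI} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

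\bibitem{FS} E. Friedlander and A. Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. 127 (1997).

\bibitem{GM} A. Ghitza and S. Mullane, \emph{Cohomological vanishing on Siegel modular varieties and applications to lifting Siegel modular forms}, arXiv:1403.2451.

\bibitem{Jan} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{Kato} K. Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Katz} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. 350, Springer, 1973.

\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem{Lan} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.

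\bibitem{Koecher} K.-W. Lan, \emph{Higher Koecher's principle}, Math. Res. Lett. 23 (2016).

\bibitem{LS} K.-W. Lan and J. Suh, \emph{Liftability of mod $p$ cusp forms of parallel weights}, Int. Math. Res. Not. (2011).

\bibitem{Tata} D. Mumford, \emph{Tata lectures on theta I}, Birkh\"auser, 1983.

\bibitem{Pet} A. Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv:2302.11389.

\bibitem{Ray} M. Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in C. P. Ramanujam---a tribute, Springer, 1978.

\bibitem{Stroh} B. Stroh, \emph{Rel\`evement de formes modulaires de Siegel}, arXiv:0812.3231.

\end{thebibliography}

\end{document}
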